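\documentclass{article}
\usepackage{amssymb,amsmath,enumerate}
\def\r{\mathbb{R}}
\def\c{\mathbb{C}}
\def\z{\mathbb{Z}}
\def\s{\mathbb{S}}
\def\M{\mathcal{M}}
\def\Sc{\mathcal{S}}
\def\T{\mathcal{T}}
\def\ep{\varepsilon}
\def\Re{\mathrm{Re}\,}
\def\Im{\mathrm{Im}\,}
\newenvironment{proof}{\trivlist\item[\hskip\labelsep{\em Proof}\,:]}{\hfill{$\Box$}\endtrivlist}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{assertion}{Claim}[section]
\title{\huge Runge's Theorem for Properly Embedded Minimal Surfaces in $\r^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that a minimal surface properly embedded in a neighborhood of a compact convex set can be approximated on that set, smoothly and with multiplicity one, by complete, connected, properly embedded minimal surfaces in $\r^3$. Infinitely many surfaces can be approximated at once. As a consequence, there is a properly embedded minimal surface whose translates approximate all the others, and there are examples that fill space at infinity at any prescribed rate.
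\end{abstract}

\section{Introduction}

For an open set $\Omega\subset\r^3$, let $\M(\Omega)$ be the set of minimal surfaces without boundary that are properly embedded in $\Omega$. They may be disconnected or empty. If $K$ is compact, $\Sigma\in\M(K)$ means that $\Sigma\in\M(\Omega)$ for some open $\Omega\supset K$. A surface $M$ is said to be {\em $\ep$-close to $\Sigma$ on $K$} if $M\cap K=\Theta(\Sigma)\cap K$ for a diffeomorphism $\Theta$ of $\r^3$ with $\|\Theta-\mathrm{Id}\|_{C^1}<\ep$. In particular, $M$ has no additional sheets in $K$. By elliptic regularity, letting $\ep\to0$ gives smooth convergence with multiplicity one in the interior of $K$.

Immersed minimal surfaces satisfy approximation theorems of Runge type \cite{approx,AL,book}. L\'opez \cite{exotic} used them to fuse any sequence of compact minimal surfaces into a complete one, and so obtained universal and space-filling examples. In $\r^n$, $n\geq5$, the approximating surfaces can be made embedded by general position \cite{AFL}. In $\r^3$ self-intersections are stable, and properly embedded minimal surfaces are known mostly for their rigidity \cite{MR,CM,MPR}.

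It is natural to ask whether a bounded piece of a properly embedded minimal surface in $\r^3$ is subject to any restriction besides being embedded. Up to approximation, it is not (see Theorem \ref{th:fusion}):
\begin{quote}
{\bf Theorem I (Runge)} {\em Let $K\subset\r^3$ be compact and convex, $\Sigma\in\M(K)$ and $\ep>0$. Then there is a complete, connected, properly embedded minimal surface in $\r^3$ that is $\ep$-close to $\Sigma$ on $K$.}
\end{quote}
As far as we know, this is the first theorem of Runge type for embedded minimal surfaces in $\r^3$. Some hypothesis on $K$ is needed. For instance, one end of a catenoid cannot be approximated on a spherical shell, because it has nonzero flux.

An embedded surface cannot approximate two surfaces that cross each other, and a properly embedded one cannot be dense. The examples of \cite{exotic} nevertheless have the following embedded counterparts (see Theorem \ref{th:universal} and Corollary \ref{co:filling}):
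\begin{quote}
{\bf Theorem II} {\em There is a connected $M\in\M(\r^3)$ such that, for every compact convex $K$, every $\Sigma\in\M(K)$ and every $\ep>0$, some translate of $M$ is $\ep$-close to $\Sigma$ on $K$.}

{\bf Theorem III} {\em For every continuous $\delta:\r^3\to(0,\infty)$ there is a connected $M\in\M(\r^3)$ with $\mathrm{dist}(x,M)<\delta(x)$ for all $x$. The area of $M$ in large balls can be made to grow faster than any given function.}
\end{quote}
Rapid area growth was obtained by Colding, Mart\'in and Minicozzi \cite{CMM} for embeddings in $\r^4$ and for immersions in $\r^3$.

The three theorems follow from a single statement. A {\em convex exhaustion} is a sequence of compact convex sets with $L_j\subset L_{j+1}^\circ$ and $\bigcup_{j\geq1}L_j=\r^3$. We put $L_0=\emptyset$.
\begin{quote}
{\bf Theorem IV (Fusion)} {\em Let $\{L_j\}$ be a convex exhaustion. For each $j\geq1$, let $K_j\subset L_j^\circ-L_{j-1}$ be compact and convex (possibly empty), $\Sigma_j\in\M(K_j)$ and $\ep_j>0$. Then there is a connected $M\in\M(\r^3)$ that is $\ep_j$-close to $\Sigma_j$ on $K_j$ for all $j$.}
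\end{quote}
In contrast with the immersed theory, we have no control of the genus or of the conformal type.

The proof has two parts. First we continue $\Sigma$ to a smooth embedded surface that is not minimal outside $K$. In the spinor representation \cite{KS,F} its mean curvature is a potential, which we replace by many point masses. Each mass produces a small catenoidal neck followed by an Enneper end, and this end stays near a plane that misses $K$. Then we replace the self-intersections by Scherk surfaces, a method that goes back to Traizet \cite{T} and Kapouleas \cite{K1}.

The main difficulty is that the immersed surface has triple points. Kapouleas \cite{K2} singled these out as the obstacle to desingularizing the surfaces given by approximation methods. We place the necks so that the ends can be ordered, each end missing the necks of the later ones. The ends can then be desingularized one at a time, at smaller and smaller scales, and no triple point is ever treated.

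The desingularization result that we need, Theorem \ref{th:desing}, is a Euclidean version of a theorem announced by Kapouleas and outlined in \cite{K2}. We know of no complete published proof, so we give one. It uses approximate solutions of high order, as in \cite{MMP}, and a decomposition into hemispheres modeled on that of Montiel and Ros \cite{MoR}.

\section{Preliminaries on Riemann surfaces}\label{sec:riemann}

\subsection{Spinors}
For $\psi,\eta\in\c^2$ put
$$\Phi(\psi,\eta)=\big(\psi_1\eta_1-\psi_2\eta_2,\ i(\psi_1\eta_1+\psi_2\eta_2),\ \psi_1\eta_2+\psi_2\eta_1\big),\qquad J\psi=(-\bar\psi_2,\bar\psi_1),$$
and write $\Phi(\psi)=\Phi(\psi,\psi)$ and ${\bf n}(\psi)=\Phi(\psi,J\psi)$. The vector $\Phi(\psi)$ is null. The vector ${\bf n}(\psi)$ is real, has length $|\psi|^2$ and is orthogonal to $\Phi(\psi)$. Moreover ${\bf n}(J\psi)=-{\bf n}(\psi)$, and ${\bf n}:\s^3\to\s^2$ is the Hopf fibration. If $\psi\neq0$, the map $\eta\mapsto\Phi(\psi,\eta)$ is injective, and its real and imaginary parts are both onto $\r^3$.

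Let $N$ be an open Riemann surface, possibly disconnected, and $X_0:N\to\r^3$ a smooth conformal immersion. We can write $dX_0=\Re(\Phi(\psi_0)\omega)$, where $\omega$ is a holomorphic 1-form without zeroes and $\psi_0:N\to\c^2-\{0\}$ is smooth. Indeed, the obstruction to lifting through the double covering $\Phi$ is removed by multiplying $\omega$ by a holomorphic function without zeroes and with suitable winding numbers. We use local primitives of $\omega$ as coordinates, and measure lengths and areas with $|\omega|$. Since $\partial_z\partial_{\bar z}X_0=\Phi(\psi_0,\partial_{\bar z}\psi_0)$ is real and normal,
$$\partial_{\bar z}\psi_0=UJ\psi_0$$
for a real function $U$ that vanishes exactly where the mean curvature does.

\subsection{A linear problem}
By \cite{BS} there is a Cauchy kernel on $N$. This is a function $k(z,\zeta)$, holomorphic off the diagonal, such that $k-1/(z-\zeta)$ is holomorphic near the diagonal. Let $S_0\subset N$ be a compact subsurface all of whose components have boundary. Choose loops $\gamma_l\subset S_0^\circ$ forming a basis of $H_1(S_0,\z)$, so that each contains an arc disjoint from the others and every component of $S_0-\bigcup\gamma_l$ meets $\partial S_0$. For $\psi\in C(S_0,\c^2)$ set
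$$\T\psi(z)=\frac1\pi\int_{S_0}k(z,\zeta)U(\zeta)J\psi(\zeta)\,dA,\qquad \mathcal P(\psi)=\Big(\Re\int_{\gamma_l}\Phi(\psi)\omega\Big)_l.$$
The operator $\T$ is compact and $\r$-linear. The function $g_0=\psi_0-\T\psi_0$ is holomorphic in $S_0^\circ$, and $\mathcal P(\psi_0)=0$. Let $\mathcal P'$ be the differential of $\mathcal P$ at $\psi_0$.

\begin{lemma}\label{lem:linear}
There are a finite dimensional real space $\mathcal G$ of $\c^2$-valued holomorphic functions near $S_0$, and a continuous linear map $\ell$ from $C(S_0,\c^2)\times\mathcal G$ to some $\r^d$, such that
$$\mathcal L(\psi,g)=\big(\psi-\T\psi-g,\ \mathcal P'\psi,\ \ell(\psi,g)\big)$$
is an isomorphism.
\end{lemma}
\begin{proof}
The map $\psi\mapsto(\psi-\T\psi,\mathcal P'\psi)$ is Fredholm. So it suffices to show that $(\psi-\T\psi-g,\mathcal P'\psi)$ has dense range when $g$ runs over all holomorphic functions near $S_0$. We can then choose $\mathcal G$ to fill the cokernel and $\ell$ to remove the kernel.

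A functional annihilating the range is given by a $\c^2$-valued measure $\sigma$ on $S_0$ and vectors $t_l\in\r^3$. Put $\hat\sigma(\zeta)=\frac1\pi\int k(z,\zeta)\,d\sigma(z)$, so that $\partial_{\bar\zeta}\hat\sigma=-\sigma$. As $\sigma$ annihilates every $g$, $\hat\sigma$ vanishes off $S_0$. Furthermore, for all $\psi$,
$$\Re\int\psi\cdot d\sigma=\Re\int_{S_0}UJ\psi\cdot\hat\sigma\,dA-2\sum_l\Re\int_{\gamma_l}t_l\cdot\Phi(\psi_0,\psi)\omega.$$
Hence $|\partial_{\bar\zeta}\hat\sigma|\leq C|\hat\sigma|$ off the loops. By Carleman's theorem \cite{Ca}, a solution of this inequality that vanishes on an open subset of a connected surface vanishes identically. Thus $\hat\sigma=0$ almost everywhere and $\sigma=0$. Testing with $\psi$ supported near an arc that belongs only to $\gamma_l$ gives $t_l=0$.
\end{proof}

\section{Preliminaries on minimal surfaces}

Balls are open unless stated otherwise. Surfaces need not be orientable, and normal variations are sections of the normal bundle. We write $\nu$ for a local unit normal, $H\nu$ for the mean curvature vector, $L=\Delta+|A|^2$, and $Q(u)=\int|\nabla u|^2-|A|^2u^2$.

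\subsection{Perturbations and limits}
A compact minimal surface is {\em nondegenerate} if $L$ has no kernel under Dirichlet conditions. Dirichlet eigenvalues decrease strictly along a strictly increasing family of domains, so all but countably many members of such a family are nondegenerate.

\begin{lemma}\label{lem:general}
Let $B_0\Subset B$ be balls. A proper minimal immersion $X:M\to B$ can be smoothly approximated on $X^{-1}(\overline B_0)$ by minimal immersions with transverse self-intersections.
\end{lemma}
\begin{proof}
Take a nondegenerate compact $M_0$ whose interior contains $X^{-1}(\overline B_0)$. Small boundary data $t$ give minimal normal graphs $X_t$ over $M_0$. If $x\neq y$ are interior points, some Jacobi field satisfies $u(x)\neq0=u(y)$. Otherwise a nontrivial combination of the Green functions with poles $x$ and $y$ would have zero Cauchy data, against unique continuation. By compactness, there is a finite dimensional space of boundary data for which $(x,y,t)\mapsto X_t(x)-X_t(y)$, $x\neq y$, is transverse to $0$ on the set in question when $t$ is small. Now apply Sard's theorem.
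\end{proof}

\begin{lemma}\label{lem:limit}
Let $\{L_j\}$ be a convex exhaustion and $M_j\in\M(L_j)$, and suppose that $M_{j+1}$ is $\delta_j$-close to $M_j$ on $L_j$, where $\sum\delta_j<\infty$. Then $M_j$ converges to some $M\in\M(\r^3)$. On a given compact subset of $L_j^\circ$, $M$ is as close to $M_j$ as we wish if $\sum_{i\geq j}\delta_i$ is small.
\end{lemma}
\begin{proof}
Let $\Theta_i$ be the diffeomorphisms in the definition of closeness. The maps $\Theta_n\circ\cdots\circ\Theta_j$ converge in $C^1$ to a diffeomorphism within $C\sum_{i\geq j}\delta_i$ of the identity. A $C^1$ limit of minimal graphs is smooth and minimal.
\end{proof}

\subsection{Enneper's surface}
\begin{lemma}\label{lem:enneper}
Let $e\in\s^3$ and $c=\alpha e+\alpha'Je$, with $|\alpha|<\sqrt3|\alpha'|$. Then $\mathcal E(w)=\Re\int_0^w\Phi(c+we)\,dw$ is an immersion of $\c$ that is at most two-to-one, and $\mathcal E^{-1}(0)=\{0\}$.
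\end{lemma}
\begin{proof}
Up to a similarity and an affine change of parameter, $\mathcal E$ is given by $x_1+ix_2=\bar w-w^3/3$, $x_3=\Re w^2$, and the old origin becomes a point of modulus $|\alpha/\alpha'|$. We have $x_1^2+x_2^2+\frac43x_3^2=|w|^2(1+|w|^2/3)^2$. So the image of $w=u+iv$ determines $w$ up to the signs of $u$ and $v$. Now $x_1=u(1-u^2/3+v^2)$ and $x_2=-v(1-v^2/3+u^2)$. The two brackets never vanish together, and neither vanishes for $|w|<\sqrt3$.
\end{proof}

\subsection{Scherk's surfaces}
For $|\beta|<1$, give $\r^2\times\r/2\pi\z$ the flat metric $dx^2+dy^2+2\beta\,dx\,dy+dz^2$. Scherk's singly periodic surface is
$$\Sc_\beta=\{\sinh x\sinh y+\beta\cosh x\cosh y=\cos z\}.$$
Throughout, $\beta$ stays in a compact set. The surface has four {\em wings}. Two of them are graphs $y=\mathrm{const}+O(e^{-R})$ with coordinates $(R,z)$, where $R=|x|$ is large. The other two are obtained by exchanging $x$ and $y$. We extend $R$ boundedly to the rest of $\Sc_\beta$. A function {\em decays} if it is $O(e^{-\gamma R})$ together with its derivatives, for some $\gamma>0$. The vertical component $\nu_z$ of the normal is a decaying Jacobi field.

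The Gauss map is a conformal diffeomorphism onto $\s^2$ minus two antipodal pairs of points of the equator. It takes $\{0\leq z\leq\pi\}$ onto a hemisphere, and $L=\frac12|A|^2(\Delta_{\s^2}+2)$.

The surface is symmetric in the plane $z=0$, which it meets in a pair $C$ of convex curves. Along $C$, with conormal $n=\partial_z$, we have $\nu_z=0$ and $\partial_n\nu=(\partial_n\nu_z)\partial_z$, and $(\partial_n\nu_z)\nu\neq0$ is the curvature vector of $C$. The four wing directions add up to zero. Therefore
\begin{equation}\label{eq:flux}
\int_C({\bf a}\cdot\nu)\,\partial_n({\bf a}'\cdot\nu)=0\qquad\mbox{for all }{\bf a},{\bf a}'\in\r^3.
\end{equation}
The horizontal position field has divergence $1+\nu_z^2$ on $\Sc_\beta$. Let $\ell_i$ be its component in the direction of the $i$-th wing, on the asymptotic half-plane at $R=\Lambda$. Then
\begin{equation}\label{eq:area}
\frac1{2\pi}\mathrm{Area}\{R\leq\Lambda\}=\sum_{i=1}^4\ell_i-\kappa+O(e^{-\Lambda/2}),\qquad\kappa=\kappa(\beta):=\frac1{2\pi}\int_{\Sc_\beta}\nu_z^2>0.
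\end{equation}

Fix a small $\delta>0$ and a smooth function $\sigma(z)$ equal to $0$ for $z\leq-\delta/2$ and to $1$ for $z\geq\delta/2$.

\begin{lemma}\label{lem:scherk}
\begin{enumerate}[(a)]
\item If $a$ decays and $\int a\nu_z=0$, then $Lv=a$ has a solution which on each wing is an affine function of $R$ plus a decaying function. It can be chosen to depend smoothly on parameters.
\item Let $\Lambda$ be large and $D=\{0\leq z\leq\pi,\ R\leq\Lambda\}$. If $v$ is orthogonal in $L^2(D,|A|^2dA)$ to $1$ and to the horizontal components of $\nu$, then
$$2\int_D|A|^2v^2\leq\int_D|\nabla v|^2,\qquad\int_Dv^2+\int_{\partial D}v^2\leq C\Lambda^2\int_D|\nabla v|^2.$$
The same holds on $D=\{-\delta\leq z\leq0,\ R\leq\Lambda\}$ if $v=0$ on $\{z=-\delta\}$.
\item There is a smooth $b$, compactly supported in $\{|z|<\delta\}$, such that
$$q(b):=\int_{|z|<\delta}\nu_z^2|\nabla\sigma|^2+2\nabla\sigma\cdot(\nu_z\nabla b-b\nabla\nu_z)+|\nabla b|^2-|A|^2b^2<0.$$
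\end{enumerate}
\end{lemma}
\begin{proof}
(a) Transfer $a\,dA$ to $\s^2$, where it has an $L^p$ density with $p>1$. Add point masses at the punctures to make it orthogonal to the two horizontal coordinates. It is then orthogonal to the kernel of $\Delta_{\s^2}+2$. Near each puncture the solution is a multiple of a logarithm plus a H\"older function. Elliptic estimates on the wings give the decay of the derivatives.

(b) The Neumann eigenvalues of a hemisphere are $0,2,2,6,\ldots$, so for $\Lambda=\infty$ the first inequality holds with $3$ in place of $2$. The case of large $\Lambda$ follows by compactness. Indeed, if $v$ has bounded energy then its mean square on a section of a wing grows at most linearly in $R$, while $|A|^2$ decays. The same observation gives the second inequality. On the thin piece, use Poincar\'e's inequality.

(c) Up to a boundary term independent of $b$, $q(b)$ equals $Q(\sigma\nu_z+b)$ computed on the slab. It vanishes for $b_0=(1_{z>0}-\sigma)\nu_z$, which is an $H^1$ limit of admissible functions. If $q\geq0$, then $b_0$ is a minimizer and $1_{z>0}\nu_z$ is a Jacobi field. This is impossible because $\partial_n\nu_z\neq0$ on $C$.
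\end{proof}
Each $b$ in (c) also serves for nearby $\beta$, so finitely many choices suffice.

\section{Removing double curves}

\begin{theorem}\label{th:desing}
Let $B_0\Subset B$ be balls, $X:M\to B$ a proper minimal immersion, and $W\subset M$ a closed subsurface. Assume that $X|_W$ is at most two-to-one, and that no point of $\partial W$ has the same image as another point of $W$. Let $\mathcal U\subset W-\partial W$ be a neighborhood of the double points of $X|_W$, and let $\eta>0$.

Then there is a proper minimal immersion $X':M'\to B_0$ such that:
\begin{enumerate}[(a)]
\item $M'$ is the part over $B_0$ of a surface obtained from $M$ by replacing $\mathcal U$ with a new piece $\mathcal U'$;
\item $\|X'-X\|_{C^1}<\eta$ off $\mathcal U'$, and $X'(\mathcal U')$ lies within $\eta$ of $X(\mathcal U)$;
\item $X'$ is injective on $(W-\mathcal U)\cup\mathcal U'$.
\end{enumerate}
\end{theorem}

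The hypotheses are stable under small perturbations. By Lemma \ref{lem:general} we may thus shrink $B$ and assume that the self-intersections are transverse. Take a ball between $B_0$ and $B$ whose boundary is transverse to $X$ and to the double curve of $X|_W$. Let $M_0$ be the preimage of its closure, and $\Gamma$ the part of the double curve that it contains. Then $\Gamma$ consists of finitely many arcs and of $k_0$ circles, parametrized by arclength $s$. After a slight modification, $M_0$ is nondegenerate, and near the ends of the arcs $\partial M_0$ is a geodesic orthogonal to $\Gamma$ in both sheets.

From now on, the {\em sheets} are the two pieces of $W$ that cross along $\Gamma$. Other parts of $M$ passing near $\Gamma$ play no role.

\subsection{Approximate solutions}
We work over a neighborhood of $M_0$, which will shrink finitely many times. Let $Y$ be an immersion close to $X$, not necessarily minimal, with double curve $\gamma(s)$. Let $Y_1(s,p)$ and $Y_2(s,q)$ be Fermi coordinates about $\gamma$ on its two sheets. Then $Y_1+Y_2-\gamma$ defines coordinates $(s,p,q)$ on a thin tube. The sheets become $\{q=0\}$ and $\{p=0\}$, and along the axis the metric is $|\gamma'|^2ds^2+dp^2+dq^2+2\beta(s)\,dp\,dq$.

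Let $\varphi(s)$ be a {\em phase} with $\varphi'>0$, increasing by $2\pi$ around each circle. Put $\lambda=\varphi'/|\gamma'|$, and let $\ep$ be the inverse of a large odd integer. Around a circle, the coordinates may return changed by a power of $(p,q)\mapsto(-q,p)$. This map, combined with $z\mapsto z+\pi$, takes $\Sc_\beta$ to $\Sc_{-\beta}$. For an odd power we let $\varphi$ increase by $\pi$ instead. In every case the surfaces $\Sc_{\beta(s)}$ form a bundle over $\Gamma$, and the construction below closes up.

Fix a vector field $\mathfrak n$ transverse to these surfaces, equal to $\partial_y$ on the wings with $R=|x|$ and to $\partial_x$ on the others. Given a function $v(s,\xi)$ on the bundle and $\theta\in\r/2\pi\z$, consider the set of points $(s,p,q)$ with
\begin{equation}\label{eq:ansatz}
\big(\lambda p/\ep,\ \lambda q/\ep,\ \varphi(s)/\ep+\theta\big)=\xi+v(s,\xi)\,\mathfrak n,\qquad\xi\in\Sc_{\beta(s)}.
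\end{equation}
Its wings are graphs over the four half-sheets. Multiply the graph functions by $\chi(\ep R)$, where $\chi$ is a fixed cutoff equal to $1$ near $0$, and continue by $Y$ outside the tube. This gives a surface $\Sigma_\theta$, with one parameter $\theta$ for each component of $\Gamma$. Each $(s,\xi)$ corresponds to a point of exactly one $\Sigma_\theta$, so in the tube the mean curvature is a function $H(s,\xi)$.

We call a function {\em composite} if it has an asymptotic expansion, valid with all derivatives, of the form
$$\sum_{k\geq0}\ep^k\big(a_k(s,\xi)+b_k(s,\ep R)\big).$$
Here $a_k$ decays. On each wing, $b_k(s,r)$ is smooth up to $r=0$, and it is cut off by a fixed function of $R$ before the wing reaches the core. The terms $a_k$ form the {\em inner part} and the terms $b_k$ the {\em outer part}. By Taylor's formula, the product of $b(s,\ep R)$ with a decaying function is composite with zero outer part. Hence the class is closed under products and under composition with smooth functions. It is also preserved by $\partial_s$ and by derivatives in $\xi$.

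We allow $Y=X+O(\ep)$ and $\varphi$ to depend smoothly on $\ep$. Scherk surfaces with nearby $\beta$ are identified by diffeomorphisms that respect $(R,z)$ on the wings. We take for $v$ a finite composite sum with $a_0=0$ and $b_0(s,0)=0$, so that $v=O(\ep)$ at fixed $\xi$. Then $\ep H$ is composite, its coefficients depend smoothly on the data, and the following hold.
\begin{enumerate}[(i)]
\item The outer part of $H$ is the mean curvature of the graphs defined by the outer parts of the graph functions. Together with the mean curvature of $Y$ outside the tube, it is a series of sections on $M$ that are smooth on each side of the preimage of $\Gamma$. It is $O(\ep)$.
\item At fixed $\xi$, $H=O(1)$ for every $Y$ and $\varphi$, because $\Sc_\beta$ is minimal.
\end{enumerate}

\begin{lemma}\label{lem:formal}
For every $K$ there are $Y$, $\varphi$ and $v$ such that $H=O(\ep^K)$, together with all its derivatives in $(s,\xi)$ in the tube and on $M$ outside it.
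\end{lemma}
\begin{proof}
Say that the data have {\em order $k$} if the outer part of $H$ is $O(\ep^k)$ and its inner part is $\ep^{k-1}a+O(\ep^k)$. In that case put $m(s)=\int_{\Sc_{\beta(s)}}a\nu_z$. By (i) and (ii), all data have order $1$. In the formulas below, $\lambda$ and $\kappa=\kappa(\beta(s))$ are evaluated at $\ep=0$.

\begin{assertion}\label{ass:moment}
For $k=1$ we have $m=-2\pi\lambda^2(\kappa/\lambda^2)'$. For data of any order, $\int m\lambda^{-2}ds=0$ on each circle.
\end{assertion}
\begin{proof}
Let $\mathcal A(\varphi)$ be the area of $\Sigma_\theta$, averaged over $\theta$. Vary $\varphi$ to $\varphi+t\phi$, where $\phi$ vanishes near the ends of the arcs. The normal velocity is $-\phi\nu_z/\lambda+O(\ep)$. Each period has length $2\pi\ep/\lambda$ and area element $(\ep/\lambda)^2dA$, to leading order. So for data of order $k$ the first variation formula gives
\begin{equation}\label{eq:first}
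\frac{d}{dt}\Big|_{t=0}\mathcal A(\varphi+t\phi)=\ep^k\int_\Gamma\frac{m\phi}{2\pi\lambda^2}\,ds+o(\ep^k).
\end{equation}
Adding a constant to $\varphi$ on a circle does not change $\mathcal A$. This proves the second statement.

To compute $\mathcal A$, split the surface at $R=\Lambda:=(\log\ep)^2$. By (\ref{eq:area}), the inner piece has averaged area $(\ep/\lambda)(\sum\ell_i-\kappa)+o(\ep)$ per unit length of $\Gamma$. The $i$-th outer piece is an $O(\ep\Lambda)$ deformation of a minimal half-sheet, whose edge has moved by $\ep\ell_i/\lambda$ along the inner conormal. It therefore loses area $\ep\ell_i/\lambda+o(\ep)$ per unit length. Thus, up to terms independent of $t$,
$$\mathcal A(\varphi+t\phi)=-\ep\int_\Gamma\frac{\kappa}{\lambda+t\phi'}\,ds+o(\ep).$$
For $k=1$, formula (\ref{eq:first}) holds at every small $t$. Integrate it in $t$, compare the terms of order $\ep$, and differentiate at $t=0$. We get $\int m\phi/(2\pi\lambda^2)=\int\kappa\phi'/\lambda^2$, as required.
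\end{proof}

Start with $Y=X$, $v=0$, and $\lambda$ a constant multiple of $\sqrt\kappa$ on each component. These data have order $1$ and $m=0$. We pass from order $k$ to order $k+1$ in three steps.

{\em Step 1.} If $k\geq2$, replace $\varphi$ by $\varphi+\ep^{k-1}\phi$. By (i) and (ii), the data still have order $k$. The change in $a$ is the derivative in the direction $\phi$ of the $\ep^0$ coefficient of $H$. By Claim \ref{ass:moment}, $m$ therefore changes by $4\pi\lambda^2(\kappa\phi'/\lambda^3)'$. Since $\kappa>0$, and $\int m\lambda^{-2}=0$ on circles, we can choose $\phi$ so that the new $m$ vanishes.

{\em Step 2.} By Lemma \ref{lem:scherk}(a), solve $L(v_k\,\mathfrak n\cdot\nu)=-a/\lambda$ on each $\Sc_{\beta(s)}$, and add $\ep^kv_k$ to $v$. A linear term $\ep^k\alpha(s)R$ is the admissible outer term $\ep^{k-1}\alpha(s)r$. It moves the wing by $O(\ep^k)$. Now $H=O(\ep^k)$ at fixed $\xi$, and the outer part of $H$ is $\ep^kh+O(\ep^{k+1})$ for some $h$.

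{\em Step 3.} Solve $Lu=-h$ for $X$, on a nondegenerate domain that is a neighborhood of $M_0$. The solution is $C^1$, and it is smooth on each side of the preimage of $\Gamma$. To see this, subtract a section that vanishes on one side and on the other has the Taylor series that cancels the jump of $h$. The right-hand side then becomes smooth.

Write $u=u_1+u_2$, where $u_1$ is smooth and $u_2=O(r^2)$ is supported where $\chi=1$. Replace $Y$ by $Y+\ep^ku_1\nu$. Add to $v$ the outer term $\ep^{k-1}\lambda u_2/(\partial_q\cdot\nu)$ on the sheet $q=0$, and the analogous term on $p=0$. By (i), the outer part of $H$ becomes $O(\ep^{k+1})$. At fixed $\xi$, the change of $Y$ alters $H$ by $O(\ep^k)$, by (ii). So does the change of $v$, which is $O(\ep^{k+1})$ there. Hence the new data have order $k+1$.
\end{proof}

\subsection{The Jacobi operator}
Fix such data with $K$ large. Below, exponents denoted by $C$ do not depend on $K$. Put $\theta=0$ on the arcs, so that $\theta$ ranges over a torus of dimension $k_0$. Let $\Sigma=\Sigma_\theta$ now be the compact piece corresponding to $M_0$. We move its boundary by $O(\ep)$ so that in the tube it lies in level sets of $s$, with $\varphi/\ep\equiv-\delta$ mod $\pi$ at the beginning of each arc and $\varphi/\ep\equiv\delta$ mod $\pi$ at its end.

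On each tube, let $-\ep w$ be the normal velocity of $\Sigma_\theta$ as the corresponding $\theta$ varies. Then $w$ is composite, with zero outer part and leading term $\nu_z/\lambda$. Moreover $Lw=O(\ep^{K-C})$, and $L({\bf a}\cdot\nu)=O(\ep^{K-C})|{\bf a}|$ for ${\bf a}\in\r^3$.

\begin{lemma}\label{lem:gap}
There is $c>0$ such that, for small $\ep$ and all $\theta$, $L$ has at most $k_0$ Dirichlet eigenvalues in $(-c,c)$ on $\Sigma$.
\end{lemma}
\begin{proof}
Let $\Lambda=(\log\ep)^2$. Cut the region $\{R\leq\Lambda\}$ along the curves $C_j=\{s=s_j\}$ where $\varphi(s_j)/\ep+\theta\in\pi\z$. We get $n_0=O(1/\ep)$ {\em cells}, and two thin {\em end pieces} for each arc. Denote all of them by $D_j$, with $C_j$ between $D_j$ and $D_{j+1}$. After dilation by $\lambda/\ep$, each $D_j$ is within $O(\ep\Lambda^C)$, in $C^3$, of a model as in Lemma \ref{lem:scherk}(b) or of its mirror image. The rest $O$ of $\Sigma$ converges in $C^2$ to $M_0$ cut along the preimage of $\Gamma$, and we identify it with this cut surface.

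Let $i_0$ be the Dirichlet index of $M_0$. By the min-max principle, the lemma follows from the next two claims.

\begin{assertion}
$Q(u)\geq c\|u\|_{L^2}^2$ on a subspace of $H^1_0(\Sigma)$ of codimension at most $n_0+i_0$.
\end{assertion}
\begin{proof}
On each cell write $u=\alpha_j+v_j$, where $\alpha_j={\bf a}_j\cdot\nu$ and ${\bf a}_j$ is orthogonal to the axis of the model. Choose ${\bf a}_j$ so that $v_j$ is orthogonal to the horizontal components of the model normal, as in Lemma \ref{lem:scherk}(b). We impose the $n_0$ conditions that $v_j$ be also orthogonal to $1$. On the end pieces put ${\bf a}_j=0$ and $v_j=u$. Set
$$\|v_j\|^2=\int_{D_j}|\nabla v_j|^2,\qquad\mathfrak v^2=\sum\|v_j\|^2,\qquad\mathfrak a^2=\ep\sum|{\bf a}_j|^2.$$
Lemma \ref{lem:scherk}(b) gives
$$Q_{D_j}(v_j)\geq\tfrac13\|v_j\|^2,\qquad\ep^{-2}\int_{D_j}v_j^2+\ep^{-1}\int_{\partial D_j}v_j^2\leq\Lambda^C\|v_j\|^2.$$
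By Green's formula,
$$Q_{D_j}(u)=Q_{D_j}(v_j)+\int_{\partial D_j}(2v_j+\alpha_j)\partial_n\alpha_j-\int_{D_j}(2v_j+\alpha_j)L\alpha_j.$$
The last term is negligible. We show that the boundary terms add up to $o(1)(\mathfrak a^2+\mathfrak v^2)$.

On the model, $\partial_n({\bf a}\cdot\nu)=0$ along $C$ when ${\bf a}$ is horizontal. On the four short sides $R=\Lambda$, the curvature of $\Sigma$ is bounded. Hence $|\partial_n\alpha_j|\leq\Lambda^C|{\bf a}_j|$ on $\partial D_j$, and the terms containing $v_j$ add up to $O(\ep^{1/2}\Lambda^C\mathfrak a\mathfrak v)$.

Two opposite short sides converge in $C^2$ to the same sheet. They have opposite conormals and asymptotically equal lengths. So the short sides contribute $o(\ep)|{\bf a}_j|^2$ to $\int\alpha_j\partial_n\alpha_j$.

By (\ref{eq:flux}), the bilinear form $B_j({\bf a},{\bf a}')=\int_{C_j}({\bf a}\cdot\nu)\partial_n({\bf a}'\cdot\nu)$ has norm $O(\ep\Lambda^C)$. On $C_j$ we have $({\bf a}_j-{\bf a}_{j+1})\cdot\nu=v_{j+1}-v_j$, and the axial component of ${\bf a}_j-{\bf a}_{j+1}$ is $O(\ep)|{\bf a}_{j+1}|$. Therefore
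$$|{\bf a}_j-{\bf a}_{j+1}|\leq\Lambda^C\big(\|v_j\|+\|v_{j+1}\|+\ep|{\bf a}_j|+\ep|{\bf a}_{j+1}|\big).$$
It follows that the remaining terms $B_j({\bf a}_j,{\bf a}_j)-B_j({\bf a}_{j+1},{\bf a}_{j+1})$ add up to $O(\ep^{1/2}\Lambda^C)(\mathfrak a^2+\mathfrak v^2)$.

The traces of $u$ on the four edges of $O$ equal ${\bf a}_j\cdot\nu$, up to an error $o(1)\mathfrak v$ in $L^2$. As the sheets are transverse, the trace inequality gives $\mathfrak a\leq C\|u\|_{H^1(O)}+o(1)\mathfrak v$. Moreover, the traces of $u\nu$ on opposite edges differ by $o(1)(\mathfrak a+\mathfrak v)$. In particular,
\begin{equation}\label{eq:garding}
Q(u)\geq Q_O(u)+\tfrac14\mathfrak v^2-o(1)\|u\|^2_{H^1(O)},\qquad\|u\|^2_{L^2(\Sigma)}\leq C\big(\|u\|^2_{H^1(O)}+\mathfrak v^2\big).
\end{equation}

Finally, require $u|_O$ to be orthogonal to the $i_0$ negative eigensections of $M_0$. If the claim fails, there is a sequence with $\ep\to0$, $\|u\|^2_{H^1(O)}+\mathfrak v^2=1$ and $\limsup Q(u)\leq0$. A weak limit $u_0$ of $u|_O$ has matching traces, so it lies in $H^1_0(M_0)$. By (\ref{eq:garding}) it satisfies $Q(u_0)\leq0$. Orthogonality and nondegeneracy force $u_0=0$. Then $u\to0$ in $L^2(O)$, and (\ref{eq:garding}) gives $\int_O|\nabla u|^2+\mathfrak v^2\to0$, a contradiction.
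\end{proof}

\begin{assertion}
$Q(u)\leq-c\|u\|_{L^2}^2$ on a subspace of $H^1_0(\Sigma)$ of dimension $n_0+i_0-k_0$.
\end{assertion}
\begin{proof}
Assign a number $f_j$ to each cell, with zero sum around each circle. Put $f_j=0$ on the end pieces and $d_j=f_{j+1}-f_j$. The discrete Poincar\'e inequality gives $\ep^2\sum f_j^2\leq C|d|^2$, where $|d|^2=\sum d_j^2$.

On the slab $|\varphi(s)-\varphi(s_j)|<\ep\delta$ about $C_j$, transplant $\sigma$ and $b$ from Lemma \ref{lem:scherk}(c) to functions $\sigma_j(s)$ and $b_j$. Let $f(s)$ equal $f_j+d_j\sigma_j$ on this slab and be locally constant between slabs. Put $b=\sum d_jb_j/\lambda(s_j)$ and $F=fw+b$. Integration by parts gives
$$Q(F)=\int w^2|\nabla f|^2+2\nabla f\cdot(w\nabla b-b\nabla w)+Q(b)-\int(f^2w+2fb)Lw.$$
The last integral is negligible, and the $j$-th slab contributes $d_j^2$ times $\lambda^{-2}q+o(1)$, where $q<0$ is the number in Lemma \ref{lem:scherk}(c). Hence $Q(F)\leq-c|d|^2$. Also $\|F\|_{L^2}\leq C|d|$.

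Next, take an $i_0$-dimensional space of smooth sections $e$, compactly supported in $M_0^\circ$, on which the form $Q$ of $M_0$ is negative definite. To each $e$ assign linearly a smooth vector field $V$ along $M_0$ with normal component $e$, vanishing near $\partial M_0$, which on the two sheets near $\Gamma$ is the restriction of an ambient field. This is possible by transversality. It induces a field $V$ along $\Sigma$, with bounded gradient. Put $u_e=V\cdot\nu$. The two forms of the second variation formula give
$$Q(u_e)=\int_\Sigma|(\nabla V)^\perp|^2+2\det(\nabla V)^\top+O(\ep^{K-C})\|e\|^2.$$
The area of the cells tends to zero, so $Q(u_e)\to Q(e)$.

Up to a negligible term containing $Lw$, the cross term is
$$Q(F,u_e)=\int\nabla f\cdot(w\nabla u_e-u_e\nabla w)+Q(b,u_e).$$
On the $j$-th slab, replace $V$ by its value ${\bf a}$ on the axis, and $\Sigma$ by the model. The error is $O(\ep\Lambda^C)|d_j|\,\|e\|$. On the model, $Q(b,{\bf a}\cdot\nu)=0$. The field $\nu_z\nabla({\bf a}\cdot\nu)-({\bf a}\cdot\nu)\nabla\nu_z$ is divergence free and has zero flux through $C$, by (\ref{eq:flux}). So its integral against $\nabla\sigma$ vanishes as well. Summing over $j$, we get $|Q(F,u_e)|\leq\ep^{1/2}\Lambda^C|d|\,\|e\|$. Therefore $Q(F+u_e)\leq-c(|d|^2+\|e\|^2)$, which proves the claim.
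\end{proof}
This completes the proof of the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{th:desing}}
Let $w_1,\ldots,w_{k_0}$ be the functions $w$ of the circles. They have disjoint supports and $\|Lw_i\|_{L^2}\leq\ep^{K-C}\|w_i\|_{L^2}$. By Lemma \ref{lem:gap}, their span is within $\ep^{K-C}$ of the sum of the eigenspaces with eigenvalue in $(-c,c)$. So the compression of $L$ to their orthogonal complement has an inverse bounded in $L^2$. By Schauder estimates at scale $\ep$, this inverse has norm at most $\ep^{-C}$ from $C^\alpha$ to $C^{2,\alpha}$.

Let $\mathcal H(u)$ be minus the $L^2(\Sigma)$ gradient of the area of the normal graph of $u$. We have $\mathcal H(0)=H$, and for $\|u\|_{C^{2,\alpha}}\leq\ep^C$,
$$\|\mathcal H'(u)-L\|_{C^{2,\alpha}\to C^\alpha}\leq\ep^{-C}\big(\ep^K+\|u\|_{C^{2,\alpha}}\big).$$
If $K$ is large, the contraction principle gives a unique small $u_\theta$, vanishing on $\partial\Sigma$ and orthogonal to the $w_i$, such that $\mathcal H(u_\theta)=\sum\mu_iw_i$ for some numbers $\mu_i$. It depends smoothly on $\theta$. Both $u_\theta$ and, by differentiating the equation, $\partial_\theta u_\theta$ are $O(\ep^{K-C})$.

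The area of the graph of $u_\theta$ is a smooth function on a torus, so it has a critical point. The boundary does not depend on $\theta$. At that point, the first variation formula therefore reads
$$\sum_i\mu_i\int_\Sigma w_i\big(\ep w_j+O(\ep^{K-C})\big)=0,\qquad j=1,\ldots,k_0.$$
Thus all $\mu_i$ vanish, and the graph is minimal.

In the tube, $\Sigma$ consists of a core close to a Scherk surface and four graphs of small slope over distinct half-sheets. Outside it, $\Sigma$ converges to $X$. So the part of $\Sigma$ that replaces $W$ is embedded, with a tubular neighborhood of width $c\ep$, and the graph of $u_\theta$ over it is embedded too. Choose the tube so thin that its sheets lie in $\mathcal U$, take $\ep$ small, and restrict to $B_0$. \hfill$\Box$

\medskip
The following consequence allows triple points.

\begin{corollary}\label{co:order}
Let $B_0\Subset B$ be balls and $X:M\to B$ a proper minimal immersion. Suppose that $M=E\cup A_1\cup\cdots\cup A_N$, where the $A_j$ are disjoint closed subsurfaces, each meeting the closed subsurface $E$ exactly in $\partial A_j$. Assume that:
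\begin{enumerate}[(a)]
\item $X$ is injective on $E$;
\item $X$ is at most two-to-one on each $A_j$;
\item no point of $\partial A_j$ has the same image as another point of $E\cup A_1\cup\cdots\cup A_j$.
\end{enumerate}
Then there are surfaces in $\M(B_0)$ converging to $X(E)$, smoothly and with multiplicity one, on $B_0-X(\bigcup A_j)$.
\end{corollary}
\begin{proof}
Apply Theorem \ref{th:desing} with $W=A_1$, to make $A_1$ embedded. The new immersion is at most two-to-one on $W=E\cup A_1$, whose boundary is $\bigcup_{j\geq2}\partial A_j$. By (c), the theorem applies again to this $W$. Take the resulting embedded piece as the new $E$.

In both steps, (c) allows us to choose $\mathcal U$ so that the closure of its image misses $X(\partial A_j)$ for the indices $j$ still to be treated. Conditions (a), (b) and (c) are stable under $C^1$ perturbations of an immersion on a compact set. So, for small $\eta$, they hold on a slightly smaller ball for the new $E$ and $A_2,\ldots,A_N$. After $N$ rounds the surface is embedded. All the replaced pieces lie as close as we wish to $X(\bigcup A_j)$.
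\end{proof}

\section{Adding Enneper ends}

Let $f:\r^3\to\r$ be smooth, proper and with positive definite Hessian, and fix $t_0>\min f$. If $f(p)\geq t_0$, let $\Pi(p)$ be the plane through $p$ orthogonal to $\nabla f(p)$. By convexity it misses $\{f<t_0\}$.

\begin{theorem}\label{th:ends}
Let $S\subset\r^3$ be a smooth properly embedded surface that is minimal in $\{f<t_0\}$ and transverse to $\{f=t\}$ for all $t\geq t_0$. Let $B\Subset B'$ be balls, and let $Z$ be the union of the planes $\Pi(p)$ with $p\in S\cap\overline{B'}$ and $f(p)\geq t_0$.

Then there are surfaces in $\M(B)$ converging to $S$, smoothly and with multiplicity one, on $B-Z$.
\end{theorem}
\begin{proof}
The surface $S$ is orientable. It has no compact component, since $f$ could not attain a maximum on it. So the inclusion $X_0$ is a conformal embedding of an open Riemann surface. Take a ball $B_1$ with $B\Subset B_1\Subset B'$, and a compact subsurface $S_0\subset S\cap B'$ whose interior contains $S\cap\overline B_1$. We use the notation of Section \ref{sec:riemann}. On $S_0\cap\mathrm{supp}\,U$ we have $f\geq t_0$, so the gradient of $f\circ X_0$ is bounded away from zero there.

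{\em The point masses.} Choose finitely many small, disjoint, closed coordinate squares in $S_0^\circ\cap\{U\neq0\}$ that miss the loops $\gamma_l$. Let $U'$ equal on each square the value of $U$ at its center, and vanish elsewhere. We can make $U'$ as close as we like to $U$ in $L^1(S_0)$. Each square has a side, which we call vertical, in whose direction the derivative of $f\circ X_0$ is at least a fixed positive constant throughout the square.

For small $h>0$ put
\begin{equation}\label{eq:scales}
a=h^5,\qquad\tau=h^{1/2},\qquad\rho=a/\tau=h^{9/2},\qquad r_0=c_1a/h=c_1h^4.
\end{equation}
In each square, pack a grid of rectangles of width $h$ and height $a/(h|U'|)$. Let $p_j$ be their centers, and $m_j=\pm a$ according to the sign of $U'$. The $p_j$ thus lie on vertical {\em columns}, at mutual distance at least $h$. The constant $c_1>0$ is fixed so that the discs of radius $3r_0$ about the $p_j$ are disjoint. Let $\Delta_j$ be the disc of radius $r_0$ about $p_j$. In $\Delta_j$ we use a coordinate $z$ centered at $p_j$.

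We consider a sequence of such configurations with $U'\to U$. We let $h\to0$ so fast that $\sum m_j\delta_{p_j}\to U\,dA$ weakly, that the heights of the rectangles are less than $h$, and that the squares are at distance greater than $h$ from each other, from the loops and from $\partial S_0$. All constants and all terms $o(1)$ below are uniform in $j$ along this sequence.

Let $\mu$ be the measure that spreads a mass $a$ uniformly on each $\Delta_j$. A disc of radius $t$ has $\mu$-measure at most $Ct(t+h)$, and $\mu$ has density at most $Ch/r_0$. Hence
\begin{equation}\label{eq:sum}
\int_{|\zeta-z|<t}\frac{d\mu(\zeta)}{|\zeta-z|}\leq C(t+h|\log h|).
\end{equation}

\begin{assertion}\label{ass:spinor}
Far along the sequence there is a map $\psi$, holomorphic on $S_0^\circ-\{p_j\}_j$ and continuous up to $\partial S_0$, with the following properties.
\begin{enumerate}[(a)]
\item $\psi=\psi_0+o(1)$ off the discs, and in $\Delta_j$
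$$\psi=\frac{\tau a^2e_j}{z^2}+\frac{ac_j}{z}+\eta_j+O\Big(\frac{|z|}{r_0}\Big),\qquad\eta_j=\psi_0(p_j)+o(1),\quad c_j=\pm\frac{J\eta_j}\pi+O(h).$$
\item $\Phi(\psi)\omega$ has no real periods. So it defines a map $X$ with $dX=\Re(\Phi(\psi)\omega)$, which agrees with $X_0$ at one base point in each component.
\item $|e_j|=1$, and ${\bf n}(e_j)$ is parallel to $\nabla f(x_j)$, where $x_j=X(p_j+a)$.
\item $c_j=\alpha_je_j+\alpha_j'Je_j$, with $|\alpha_j|\leq(1+o(1))|\alpha'_j|$.
\end{enumerate}
\end{assertion}
\begin{proof}
Let $k_j=k(\cdot,p_j)$ and $k_j'=\partial_\zeta k(\cdot,p_j)$. Define continuous functions $\tilde k_j$ and $\tilde k'_j$ by replacing, inside $\Delta_j$, the principal parts $1/z$ and $1/z^2$ with $\bar z/r_0^2$ and $\bar z^2/r_0^4$. Then $\tilde k_j$ is the average of $k(\cdot,\zeta)$ over $\zeta\in\Delta_j$. Set
$$\T_h\psi=\frac1\pi\sum_jm_j\tilde k_jJ\psi(p_j).$$
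By (\ref{eq:sum}) and weak convergence, $\T_h\psi\to\T\psi$ uniformly for each continuous $\psi$, and the images of the unit ball under all the $\T_h$ form an equicontinuous family.

Let $\mathcal L_h$ be the operator of Lemma \ref{lem:linear} with $\T_h$ in place of $\T$. It has index zero, and the usual argument for collectively compact operators \cite{An} shows that it has a uniformly bounded inverse. Namely, unit vectors with $\mathcal L_h(\psi,g)\to0$ would subconverge to a unit vector in the kernel of $\mathcal L$.

Choose $e_j^0\in\s^3$ with ${\bf n}(e^0_j)$ parallel to $\nabla f(X_0(p_j))$. Replacing $e_j^0$ by $Je_j^0$ if necessary, we may assume that the component of $J\psi_0(p_j)$ along $e_j^0$ is not larger than its component along $Je^0_j$. Consider parameters $c'_j,e_j\in\c^2$ with $|c_j'|\leq h$ and $|e_j-e_j^0|\leq1$. By (\ref{eq:sum}), the function $G=\sum(ac_j'\tilde k_j+\tau a^2e_j\tilde k_j')$ is $O(h)$. The contraction principle gives a unique solution $(\tilde\psi,g)=(\psi_0,0)+o(1)$ of
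$$\tilde\psi-\T_h\tilde\psi-g=g_0+G,\qquad\mathcal P(\tilde\psi)=0,\qquad\ell(\tilde\psi-\psi_0,g)=0,$$
and it is continuous in the parameters. Put
$$\eta_j=\tilde\psi(p_j),\qquad c_j=\frac{m_j}{\pi a}J\eta_j+c_j',\qquad\psi=g_0+g+\sum_j(ac_jk_j+\tau a^2e_jk_j').$$
Off the discs $\psi=\tilde\psi$, so the real periods on the loops $\gamma_l$ vanish. In $\Delta_j$, the regular part of $\psi$ is bounded and has value $\eta_j$ at $p_j$. Its derivative $\eta_j'$ at $p_j$ is therefore $O(1/r_0)$, and (a) holds.

The residue of $\Phi(\psi)\omega$ at $p_j$ is $2a\Phi(c_j,\eta_j)+2\tau a^2\Phi(e_j,\eta_j')$. As $\Phi(J\eta_j,\eta_j)$ is real, the real period about $p_j$ vanishes if and only if
\begin{equation}\label{eq:residue}
\Im\Phi(c_j',\eta_j)=-\tau a\,\Im\Phi(e_j,\eta_j').
\end{equation}
Let $\hat c_j'$ be the solution of least norm of this linear equation, with $\eta_j$ and the right-hand side kept fixed. It is $O(\tau h)$.

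Define $x_j$ by integrating $\Re(\Phi(\psi)\omega)$ from the base point to $p_j+a$. We use a fixed path of bounded length that avoids the discs, except for a final radial segment in $\Delta_j$. By (a), $x_j=X_0(p_j)+o(1)$. A local section of the Hopf fibration through $e_j^0$ then gives a unit spinor $\hat e_j=e_j^0+o(1)$ with ${\bf n}(\hat e_j)$ parallel to $\nabla f(x_j)$.

The map $(c_j',e_j)_j\mapsto(\hat c_j',\hat e_j)_j$ is continuous and preserves a product of closed balls. At a fixed point, given by Brouwer's theorem, (\ref{eq:residue}) holds and (b), (c) and (d) follow.
\end{proof}

Fix a large constant $T$. Let $A_j=\{0<|z|\leq Ta\}\subset\Delta_j$, and let $E$ be the complement in $S_0$ of the discs $\{|z|<Ta\}$. By (a), $|\psi-\psi_0|\leq C/T+o(1)$ on $E$, and $X=X_0+o(1)$ there. Two points in the same component of $E$ can be joined in $E$ by a path of length at most $C$ times the distance between their images under $X_0$. Hence, for large $T$, {\em $X$ is an embedding on $E$}.

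Integrating radially in $\Delta_i$ and $\Delta_j$, and outside the discs in between, produces an error $o(1)\,\mathrm{dist}(p_i,p_j)+O(a|\log h|)$. Since $a|\log h|=o(r_0)$, we also get
\begin{equation}\label{eq:lip}
x_i-x_j=X_0(p_i)-X_0(p_j)+o\big(|X_0(p_i)-X_0(p_j)|\big).
\end{equation}

\begin{assertion}\label{ass:end}
On $A_j$ the map $X$ is a proper immersion and is at most two-to-one. No point of $\partial A_j$ has the same image as another point of $A_j$. Moreover $|X-x_j|\leq Ca$ on $\partial A_j$, and
\begin{equation}\label{eq:height}
|(X-x_j)\cdot{\bf n}(e_j)|\leq C\rho^{1/3}|X-x_j|^{2/3}\quad\mbox{on }A_j.
\end{equation}
\end{assertion}
\begin{proof}
Drop the index $j$. Put $\zeta=a/z$, so that $|\zeta|\geq1/T$, and $w=\tau\zeta$. Then
\begin{equation}\label{eq:local}
\Phi(\psi)\,dz=-a\,\Phi\big(c+we+\eta/\zeta+O(h/|\zeta|^2)\big)\,d\zeta.
\end{equation}
By Claim \ref{ass:spinor}(d), $|c+we|$ is comparable to $1+|w|$. So the spinor in (\ref{eq:local}) does not vanish for large $|\zeta|$. It does not vanish for bounded $\zeta$ either, because $\eta$ and $J\eta$ are orthogonal. Integrating, with $\mathcal E$ as in Lemma \ref{lem:enneper},
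\begin{equation}\label{eq:shape}
X-x_j=-\rho\,\mathcal E(w)+O\big(a\log(2+|\zeta|)+a|w|\big).
\end{equation}
The pairs $(c,e)$ stay in a compact subset of those allowed in that lemma. So $|\mathcal E(w)|$ is uniformly comparable to $|w|+|w|^3$. Hence $|X-x_j|$ is comparable to $\rho(|w|+|w|^3)$ for large $|\zeta|$, and it is $O(a)$ for bounded $\zeta$. This gives properness.

As $\Phi(e)\cdot{\bf n}(e)=0$, the left side of (\ref{eq:height}) is $O(\rho|w|^2)$ for $|w|\geq1$, which proves the inequality there. For $|w|\leq1$ it follows from $|X-x_j|\leq C\rho$.

Suppose that, along a subsequence, three distinct points of some $A_j$ have the same image. Their coordinates $\zeta$ are then all bounded, or else have comparable moduli tending to infinity. Dilate the parameter so that they stay in a compact subset of $\c^*$. By (\ref{eq:local}) and (\ref{eq:shape}), suitable rescalings of $X-x_j$ subconverge in $C^1_{\rm loc}$ to one of the following immersions.
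\begin{itemize}
\item If $\zeta$ is bounded, to $\Re\int\Phi(\pm J\eta/\pi+\eta/\zeta)\,d\zeta$. This is an embedded catenoid.
\item If $\zeta\to\infty$ and $w\to0$, to an embedded punctured plane.
\item If $w$ stays in a compact subset of $\c^*$, to an Enneper surface.
\item If $w\to\infty$, rescale the component along ${\bf n}(e)$ and the orthogonal components separately. Up to a linear isomorphism and a rotation of $w$, the limit is $w\mapsto(w^3,\Re w^2)$ on $\c^*$.
\end{itemize}
Each limit is at most two-to-one. For the last one, note that the three values of $\Re w^2$ over a given $w^3$ add up to zero and are not all zero. Distinct points with the same image cannot merge under $C^1$ convergence to an immersion, so we have a contradiction.

Finally, a point with the same image as a point of $\partial A_j$ has bounded $\zeta$. The statement on $\partial A_j$ thus follows from the embeddedness of the catenoid.
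\end{proof}

Number the points so that $f(x_1)\geq f(x_2)\geq\cdots$.

\begin{assertion}\label{ass:order}
If $i<j$, then $X(A_i)\cap X(\partial A_j)=\emptyset$.
\end{assertion}
\begin{proof}
Suppose not, and put $d=|x_i-x_j|$. By (\ref{eq:lip}), $d$ is comparable to the distance from $p_i$ to $p_j$, and so $r_0\leq Cd$. Strong convexity, Claim \ref{ass:spinor}(c) and (\ref{eq:height}) give
$$f(x_i)-f(x_j)+d^2/C\leq\nabla f(x_i)\cdot(x_i-x_j)\leq C\rho^{1/3}d^{2/3}.$$
Both summands on the left are nonnegative. From the second, $d\leq C\rho^{1/4}=Ch^{9/8}$. Hence $p_i$ and $p_j$ lie on the same column. The columns are uniformly transverse to the level sets of $f$, so (\ref{eq:lip}) gives $d\leq C(f(x_i)-f(x_j))$. Then $d\leq C\rho=Ch^{9/2}$, which contradicts $c_1h^4\leq Cd$.
\end{proof}

Since $X(\partial S_0)$ misses $\overline B_1$, $X$ restricts to a proper minimal immersion of $X^{-1}(B_1)$ into $B_1$. By the embeddedness of $E$ and Claims \ref{ass:end} and \ref{ass:order}, it satisfies the hypotheses of Corollary \ref{co:order}. By (\ref{eq:height}), the sets $X(A_j)\cap B_1$ lie within $o(1)$ of $Z$. On compact subsets of $B-Z$, the surfaces $X(E)$ converge to $S$ in $C^1$ with multiplicity one, and hence smoothly. A diagonal sequence of the embedded surfaces given by the corollary proves the theorem.
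\end{proof}

\section{Fusion theorems for embedded minimal surfaces}

When we compose approximations, we tacitly make the earlier ones on slightly larger compact sets.

\begin{lemma}\label{lem:runge}
Let $K$ be compact and convex, $\Sigma\in\M(K)$ and $\ep>0$. Then some $M\in\M(\r^3)$ is $\ep$-close to $\Sigma$ on $K$.
\end{lemma}
\begin{proof}
Choose $f$ as in the previous section, and a regular value $t_0$ of $f|_\Sigma$, such that $K\subset\{f<t_0\}$ and $\Sigma\in\M(\{f\leq t_0\})$. Identify $\{f\geq t_0\}$ with $\s^2\times[t_0,\infty)$. For $t$ near $t_0$, the closed curves $\Sigma\cap\{f=t\}$ move by an isotopy of $\s^2$. Continue this isotopy for all $t\geq t_0$. Its trace extends $\Sigma\cap\{f\leq t_0\}$ to a surface $S$ as in Theorem \ref{th:ends}, and $Z$ misses $\{f<t_0\}$.

Hence, for every ball $B\supset K$, $\Sigma$ can be approximated on $K$ by surfaces in $\M(B)$. Repeat this along an exhaustion by closed balls and apply Lemma \ref{lem:limit}.
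\end{proof}

\begin{lemma}\label{lem:two}
Let $K$ and $K'$ be disjoint compact convex sets contained in a ball $B$, let $\Sigma\in\M(K)$ and $\Sigma'\in\M(K')$, and let $\ep>0$. Then some $M\in\M(B)$ is $\ep$-close to $\Sigma$ on $K$ and to $\Sigma'$ on $K'$.
\end{lemma}
\begin{proof}
We may assume that $K\subset\{x_3<-4b\}$ and $K'\subset\{x_3>4b\}$, with $b>0$. It suffices to approximate $\Sigma$ on $K$ by a surface in $\M(B)$ contained in $\{x_3<-b/2\}$. Indeed, we can then do the same for $\Sigma'$ in $\{x_3>b/2\}$ and take the union.

By Lemma \ref{lem:runge}, we may assume that $\Sigma\in\M(\r^3)$. Take balls $B\Subset B_1\Subset B'$. Let $f$ be the squared distance to a point very far down the $x_3$-axis, so that in $B'$ its level spheres and their tangent planes are almost horizontal. Choose a regular value $t_0$ of $f|_\Sigma$ and a slightly larger $t_1$, such that $\{t_0\leq f\leq t_1\}\cap\overline{B'}\subset\{-3b<x_3<-2b\}$ and $K\subset\{f<t_0\}$.

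Extend $\Sigma\cap\{f\leq t_0\}$ to a surface $S$ as in the previous proof. This time use an isotopy that, by time $t_1$, has moved the curves into a small disc about the downward direction, and keeps them there. Then $S\cap\overline{B'}\subset\{f\leq t_1\}$. So both $S\cap B_1$ and $Z\cap B_1$ lie in $\{x_3<-b\}$, and $Z$ misses $K$. Theorem \ref{th:ends} gives surfaces in $\M(B_1)$ that approximate $\Sigma$ on $K$ and eventually miss $\overline B\cap\{x_3\geq-b/2\}$.
\end{proof}

\begin{theorem}[Fusion]\label{th:fusion}
Let $\{L_j\}$ be a convex exhaustion, $K_j\subset L_j^\circ-L_{j-1}$ compact convex sets, $\Sigma_j\in\M(K_j)$ and $\ep_j>0$. Then there is a complete, connected, properly embedded minimal surface in $\r^3$ that is $\ep_j$-close to $\Sigma_j$ on $K_j$ for all $j$.
\end{theorem}
\begin{proof}
Insert one more set in the exhaustion and one more small closed ball among the $K_j$. On this ball prescribe a piece of catenoid, with a tolerance so small that the resulting surface cannot be flat.

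Lemma \ref{lem:runge} gives $M_1\in\M(L_1)$ close to $\Sigma_1$ on a neighborhood of $K_1$. Given $M_{j-1}\in\M(L_{j-1})$, apply Lemma \ref{lem:two} to $L_{j-1}$ and to a small convex neighborhood of $K_j$. We get $M_j\in\M(L_j)$, close to $M_{j-1}$ on the first set and to $\Sigma_j$ on the second. If the tolerances decrease fast enough, Lemma \ref{lem:limit} gives $M\in\M(\r^3)$ with the required approximation properties.

The surface $M$ is complete because it is proper. By the strong halfspace theorem \cite{HM}, two disjoint, connected, properly immersed minimal surfaces in $\r^3$ are parallel planes. Since $M$ is not flat, it is connected.
\end{proof}

Theorem I is the case $K_1=K$ and $K_j=\emptyset$ for $j\geq2$.

\begin{corollary}\label{co:filling}
Let $\delta:\r^3\to(0,\infty)$ be continuous and $\mathcal F:[1,\infty)\to\r$ increasing. There is a connected $M\in\M(\r^3)$ such that $\mathrm{dist}(x,M)<\delta(x)$ for all $x$, and $\mathrm{Area}(M\cap\{|x|<r\})>\mathcal F(r)$ for all $r\geq1$.
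\end{corollary}
\begin{proof}
Take a locally finite cover of $\r^3$ by balls $U_j$ with $\mathrm{diam}\,U_j<\min\{1/2,\inf_{U_j}\delta\}$. Choose points of the $U_j$ with distinct nonzero norms, and number them by increasing norm. Let $K_j\subset U_j$ be closed balls about these points, so small that they lie in disjoint spherical shells about the origin. They satisfy the hypothesis of Theorem \ref{th:fusion}.

Let $\Sigma_j$ consist of enough parallel planes that its area in $K_j$ exceeds $|\mathcal F(1)|+|\mathcal F(j+1)|+1$, and choose $\ep_j$ small. Then $M$ meets every $U_j$. For $r\geq1$, the ball $\{|x|<r\}$ contains at least $[r]$ of the sets $K_j$, and so contains one with $j\geq[r]$. This gives the area bound.
\end{proof}

\subsection{Universal minimal surfaces}

\begin{theorem}\label{th:universal}
There is a connected $M\in\M(\r^3)$ such that, for every compact convex $K$, every $\Sigma\in\M(K)$ and every $\ep>0$, some translate of $M$ is $\ep$-close to $\Sigma$ on $K$.
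\end{theorem}
\begin{proof}
Every surface in $\M(\r^3)$ is the zero set of a smooth function having $0$ as a regular value. These functions form a subset of the separable metrizable space $C^1_{\rm loc}(\r^3)$, so they contain a countable dense subset. Convergence of such functions implies that their zero sets become arbitrarily close on each compact set. We thus obtain a sequence $\{\Sigma_j\}\subset\M(\r^3)$ that approximates every member of $\M(\r^3)$ on every compact set. We may assume that each term occurs infinitely often.

Choose vectors $v_j$ diverging so fast that the balls $K_j=\{|x-v_j|\leq j\}$ lie in disjoint spherical shells about the origin. Theorem \ref{th:fusion} gives a connected $M\in\M(\r^3)$ such that $M-v_j$ is $1/j$-close to $\Sigma_j$ on $\{|x|\leq j\}$ for all $j$. The translates of $M$ therefore approximate every member of $\M(\r^3)$ on every compact set. By Lemma \ref{lem:runge}, they approximate every $\Sigma\in\M(K)$ on $K$.
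\end{proof}

\end{document}
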